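# VOLUME AND DIAMETER OF THE OBSTRUCTED ENDS OF THE MODULI SPACE OF ANTI-SELF-DUAL CONNECTIONS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $P$ be a principal bundle with structure group $G=\mathrm{SU}(2)$ or $\mathrm{SO}(3)$ over a closed, connected, oriented Riemannian four-manifold $(X,g)$. We write $M$ for its moduli space of anti-self-dual (ASD) connections, $\overline M$ for the Uhlenbeck compactification, $M^*$ for the irreducible part, and $M^\circ\subset M^*$ for the manifold on which $H^2_A=0$. The $L^2$ norm on one-forms gives a length to each path in $M$ and a Riemannian metric to $M^\circ$. This article concerns the size of the ends of $M$, especially those at which gluing is obstructed.

**(a) Main results.** Groisser and Parker [G-P87], [G-P89] and Donaldson [D90] conjectured that the volume and diameter are finite. Feehan [F95, Theorem 1.1] proved this for simply connected $X$ and generic $g$, provided that $b^+(X)=0$, or that $G=\mathrm{SO}(3)$ and $w_2(P)\neq0$. The case $G=\mathrm{SU}(2)$, $b^+>0$ was left open there. We remove all the topological hypotheses for generic real-analytic metrics, and we show that some hypothesis on the metric is necessary.

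Realise $X$ as a real-analytic submanifold of a Euclidean space, and fix any sufficiently thin closed tube about $X$ in its complexification. Let $\mathcal E$ be the separable Banach space of real symmetric two-tensors which extend continuously to the tube and holomorphically to its interior. The metrics in $\mathcal E$ form an open set $\mathcal R$, which is $C^\infty$-dense among all smooth metrics. Distances in a subset of $M$ are measured by paths in that subset. As in [F95], its *diameter* is the sum of the diameters of its components.

**Theorem 1.1.** *Let $X$ be any closed, connected, oriented four-manifold and $P$ any $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$ bundle over $X$. Suppose that either*

1. *$g$ lies in a certain residual subset of $\mathcal R$, independent of $P$, or*
2. *$g$ is smooth and $H^2_{A_0}=0$ at every point $(A_0,\mathbf p)$ of $\overline M\setminus M$.*

*Then $M^\circ$ has finite volume. Each of $M$, $M^*$, $M^\circ$ has finitely many components, finite diameter and compact metric completion. In case (1), all points of $M^*\setminus M^\circ$ have abelian holonomy algebra, so $M^*=M^\circ$ when $X$ is simply connected.*

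Case (2) contains Feehan's theorem, by the generic metrics theorems [F-U], [D-K]. Case (1) is the main point. It allows every $b^+$ and every fundamental group, however singular the space of flat connections may be.

**Theorem 1.2.** *There is a smooth metric on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ for which the $\mathrm{SU}(2)$ moduli space with $c_2=1$ has a connected component that lies in $M^\circ$ and has infinite diameter.*

Thus the conjecture is false for unrestricted smooth metrics. So is Donaldson's conjecture [D89] that the metric completion is $\overline M$. We do not decide whether (1) holds for a residual set of $C^\infty$ metrics or for every analytic metric, nor whether the volume can be infinite.

**(b) History.** The metric was computed for charge one over $S^4$ in [D-M-M], [G-P87], [Hab], and over the projective plane in [G90]. Groisser and Parker treated charge one over simply connected definite manifolds [G-P89]. Feehan reached higher charge by estimating differentials of bubble tree gluing maps, and Peng [Pe] obtained related estimates. Obstructed ends were described by Taubes [T84] and Donaldson [D86], [D87]. I know of no earlier general finiteness theorem for them.

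We use Taubes' ansatz $A+d_A^*u$ [T82], a variant of the scale-invariant norms of [T88] and [F-L], and the parametrix of [D-K, §7.2]. We differentiate the gluing equation as in [F95]. Chapter 4 makes the Freed–Uhlenbeck argument quantitative, and Lemma 2.1 is in the spirit of [K-O-S].

**(c) Outline and strategy.**

*(i) Charts.* Chapter 3 covers the ends by zero sets of obstruction maps $\Psi$ on bounded semialgebraic parameter spaces. A whole cluster of bubbles is described by one set of ADHM matrices, of size $\delta$, and the charts have bounded differential in $L^2$. For analytic metrics, $\Psi$ agrees to any order in $\delta$ with a map definable in an o-minimal structure.

*(ii) Transversality.* Chapter 4 shows that, generically, the first eigenvalue of $d_A^+d_A^*$ is at least a fixed power of $\delta$. In Chapter 5 we can therefore project a definable zero set onto the true one.

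*(iii) The example.* Chapter 6 confines an end to a neighbourhood of a spiral of infinite length.

## 2. Preliminaries

Our conventions are those of [D-K]. We write $\|\cdot\|_p$ for the $L^p$ norm and, on self-dual forms, $d_A^*$ for the adjoint of $d_A^+$. Constants may depend on a bound for the energy.

**2.1. Definable sets.** *Definable* refers to the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ [vdD-M]. Besides cell decomposition, definable choice and dimension theory [vdD], we use the following facts.

**(D1)** In a bounded definable family of sets of dimension at most $j$, the $j$-dimensional volumes are bounded. This follows from uniform finiteness and Crofton's formula.

**(D2)** A bounded definable set is a finite union of $C^1$ cells on each of which the inner distance is at most a constant times the Euclidean distance [K-P].

**(D3)** Call a function *constructible* if it lies in the algebra generated by globally subanalytic functions and logarithms of positive ones. Such functions are definable. If $f(z,x)$ is constructible and integrable in $x$ for every $z$, then $\int f(z,x)\,dx$ is constructible [C-M, Theorem 1.3].

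**Lemma 2.1.** *Let $Y\subset\mathbb R\times\mathbb R^n$ be bounded and definable. For all but finitely many $s$ there is a constant $C_s$ such that, at every point of $Y$ above $s$, the tangent cone of $Y$ contains a vector with first component $1$ and length at most $C_s$.*

*Proof.* Let $m(y)\le\infty$ be the least length of such a vector at $y$. If the lemma fails, $m$ is unbounded on the fibre over every $s$ in an interval $I$. Choose $y(s,\tau)$ definably in that fibre with $m\ge\tau$. The piecewise $C^1$ curves $s\mapsto y(s,\tau)$ have length at least $\tau|I|$, contrary to (D1). $\square$

**2.2. Instantons over $\mathbb R^4$.** Let $T$ be a symmetric quaternionic $k\times k$ matrix, $q$ a row vector, and $\Delta(y)=\binom{q}{T-y}$. The pairs for which $\Delta^*\Delta$ is everywhere real and invertible form a semialgebraic manifold $\mathcal N_k$. Its quotient by the free action of $\mathrm O(k)$ is the framed moduli space. The instanton $B$ is the projected connection on $\ker\Delta^*$, and the same projection defines a connection $\mathbb B$ over $\mathcal N_k\times\mathbb R^4$. Tangent vectors $v$ are always taken orthogonal to the $\mathrm O(k)$ orbits.

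**(A1)** Contraction of $v$ with the curvature of $\mathbb B$ gives a one-form $\alpha$. The map $v\mapsto\alpha$ is, up to a constant, an isometry onto the $L^2$ kernel of $d_B^*+d_B^+$ [Ma].

**(A2)** If invertibility is dropped, the quotient is homeomorphic to the space of framed ideal instantons on $\mathbb R^4$ [D-K, §3.4]. So bounded data whose energy does not concentrate are precompact in $\mathcal N_k$. By scaling, $|(T,q)|$ is comparable to the radius outside which $B$ has a given small energy.

**(A3)** The Green function of $\nabla_B^*\nabla_B$ on the adjoint bundle is rational in the data and the two points [C-G-T].

**(A4)** If $|(T,q)|\le\delta$, then on $|y|\ge2\delta$ the first coordinate trivialises $\ker\Delta^*$. Expanding $(T-y)^{-1}$ shows that the potential $b$ of $B$ satisfies $|\nabla^jb|\le C\delta^2|y|^{-3-j}$. Likewise the $v$-component of the potential of $\mathbb B$ is $O(|v|\delta|y|^{-2})$, and $\alpha=O(|v|\delta|y|^{-3})$.

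**2.3. Curvature estimates.** There is a small $\varepsilon_0$ such that an ASD connection with energy $\varepsilon\le\varepsilon_0$ on a small annulus $r_-\le r\le r_+$ (any annulus, in $\mathbb R^4$) satisfies
$$r^2|F|\le C\sqrt\varepsilon\,\big((r_-/r)^{19/10}+(r/r_+)^{19/10}\big),\qquad 2r_-\le r\le r_+/2.\tag{2.1}$$
See [D-K, §7.3] and [G-P97], where the sharp exponent $2$ is obtained.

Suppose that $A_n\to(A_0,\mathbf p)$, where $\mathbf p$ has total multiplicity $l\ge1$. We use bubble tree convergence [T88], [F95, Chapter 4] in the following form. Along a subsequence there are at most $l$ centres $y_n^i$ and scales $\lambda_n^i\to0$ at which the rescaled connections converge, off finite sets, to non-flat instantons. These account for all the lost energy. Consequently
$$|F_{A_n}|\le Cd_n^{-2},\qquad d_n(x)=\min_i\operatorname{dist}(x,y_n^i),\tag{2.2}$$
since otherwise further energy would concentrate.

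If $\phi$ is a self-dual or anti-self-dual form with components $\phi_1,\phi_2,\phi_3\in\mathfrak{su}(2)$, let $[\phi,\phi]$ denote the triple of their commutators. Put
$$\rho(A)=\int_X|[F_A,F_A]|^{1/2}.$$
The integrand is bounded in $L^2$, so $\rho$ is continuous on $\overline M$.

If $[\phi,\phi]=0$ and $d_A\phi=0$, then locally where $\phi\neq0$ we have $\phi=\sigma\otimes\omega$ with $|\sigma|=1$. It follows that $\nabla_A\sigma\wedge\omega=0$, so $\nabla_A\sigma=0$ [F-U]. Thus, for an analytic metric, $\rho(A)=0$ exactly when the holonomy algebra is abelian. In particular $[F,F]\not\equiv0$ for a non-flat instanton on $\mathbb R^4$, and
$$\rho(A_n)\ge c\max_i(\lambda_n^i)^2.\tag{2.3}$$

**2.4. Correction of almost ASD connections.** Let $\Omega_j(x)$ be the annulus about $x$ with radii $2^j$ and $2^{j+1}$. Define
$$\|\xi\|_\sharp=\sup_x\sum_{j\in\mathbb Z}\|\xi\|_{L^2(\Omega_j(x))},\qquad \|a\|_W=\|\nabla_Aa\|_2+\|a\|_4,$$
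and let $\|\cdot\|_-\le\|\cdot\|_{4/3}$ be the norm dual to $\|\cdot\|_W$. The Kato, Sobolev and Hardy inequalities give
$$\|\xi\|_2+\sup_x\int\frac{|\xi|}{\operatorname{dist}(x,\cdot)^2}\le C\|\xi\|_\sharp,\qquad \big\||a||a'|\big\|_\sharp\le C\|a\|_W\|a'\|_W.\tag{2.4}$$
For an ASD connection, all but boundedly many of the $\Omega_j(x)$ lie in boundedly many consecutive strings of small total energy. Hence (2.1) gives $\|F_A\|_\sharp\le C$.

Let $\mu(A)$ be the smaller of $1$ and $\inf\|d_A^*\psi\|_2/\|\psi\|_2$, taken over self-dual $\psi$. When $\mu(A)>0$, put $G_A=(d_A^+d_A^*)^{-1}$ and $P_A=d_A^*G_A$.

**Lemma 2.2.** *Let $\mu=\mu(A)>0$ and suppose $\varepsilon:=\mu^{-2}\|F_A^+\|_\sharp\le c\mu^2$, with $c$ small.*

(a) *$\|G_A\xi\|_\infty+\|P_A\xi\|_W\le C\mu^{-2}\|\xi\|_\sharp$ and $\mu\|G_A\xi\|_W+\|P_A\xi\|_2\le C\mu^{-1}\|\xi\|_-$.*

(b) *There is a unique small $\zeta$ such that $\Pi A=A+a$, with $a=P_A\zeta$, is ASD. We have $\|a\|_W\le C\varepsilon$, $\|a\|_2\le C\mu^{-1}\|F_A^+\|_-$ and $\mu/2\le\mu(\Pi A)\le2\mu$. Moreover*
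$$\|d\Pi(b)-(1-P_Ad_A^+)b\|_2\le C\varepsilon\mu^{-1}\|b\|_2.$$

(c) *Over $\mathbb R^4$ these estimates hold with $\mu=1$, for data that also lie in $L^{4/3}$. If $B$ is an instanton, then $\|\nabla_BP_B\xi\|_\sharp\le C\|\xi\|_\sharp$.*

*Proof.* (a) Put $u=G_A\xi$ and $a=d_A^*u$. The Weitzenböck formula for $d_A^+d_A^*$ involves $F_A^+$ but not $F_A^-$. It gives $\|u\|_W\le C\mu^{-1}\|a\|_2$, whence the second estimate. With Kato's inequality and (2.4) it also gives $\|u\|_\infty\le C(\|\xi\|_\sharp+\|u\|_2)$.

Integration by parts gives $\|a\|_4^2\le C\|u\|_\infty\|\nabla_Aa\|_2$. Since $|d_A^*a|\le C|F_A^+||u|$, the Weitzenböck formula on one-forms now bounds $\|a\|_W$ by $C(\|\xi\|_2+\|u\|_\infty)$.

(b) Solve $\zeta=-F_A^+-(P_A\zeta\wedge P_A\zeta)^+$ by contraction. All but the last estimate follow from (a). With $u=G_A\zeta$, the derivative is $b'=b+b\cdot u+d_A^*\dot u$, where $b\cdot u$ is a pointwise bilinear expression. It satisfies $d_A^+b'=-[a\wedge b']^+$. The operator $1-P_Ad_A^+$ is an orthogonal projection, and
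$$b'=(1-P_Ad_A^+)(b+b\cdot u)-P_A[a\wedge b']^+.$$
Now apply (a).

(c) Over $\mathbb R^4$ the lower order terms are absent. For the last claim, fix $x$. The kernel inverting $d^*+d^+$ is homogeneous of degree $-3$. So for $a$ compactly supported in $\mathbb R^4\setminus\{x\}$,
$$\sum_j\big\||\nabla a|+|a|/r\big\|_{L^2(\Omega_j)}\le C\sum_j\|(d^*+d^+)a\|_{L^2(\Omega_j)},$$
a source in $\Omega_i$ contributing to $\Omega_j$ with a factor $C2^{-|i-j|}$. On a string of annuli of small energy, (2.1) gives a gauge in which $r|B|$ is small, so the inequality persists for $B$. Apply it to $P_B\xi$, cut off at the ends of the string. The cutoff terms and the remaining annuli are controlled by (a). $\square$

## 3. Gluing maps and their differentials

**3.1. Construction.** Fix an ideal connection $(A_0,\mathbf p)$ with total multiplicity $l\ge1$, and a line of metrics $g_s=g+sh$. Self-dual forms for nearby metrics are identified by projection. Write $H^j=H^j_{A_0}$, and let $\Gamma$ be the stabiliser of $A_0$.

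The Kuranishi construction gives connections $A_t$, depending on $s$ and $t\in H^1$, with $F^+(A_t)=\kappa(s,t)\in H^2$. Let $\mathrm{pr}$ be the projection onto $H^2$, and put
$$G_0=(d_{A_t}^+d_{A_t}^*+\mathrm{pr})^{-1},\qquad P_0=d_{A_t}^*G_0.$$
Near each point of $\mathbf p$, fix coordinates and a radial gauge for $A_0$. Let $a_t$ be the potential of $A_t$ in that gauge.

Split the multiplicities of $\mathbf p$ into positive integers $k_1,\dots,k_m$, with $k_i$ attached to the point $p_i$. There are finitely many such splittings. A parameter is a tuple
$$z=\big(s,t,(x_i,T_i,q_i)_{i=1}^m\big),\qquad (T_i,q_i)\in\mathcal N_{k_i},\quad \operatorname{tr}T_i=0.$$
Put $\delta^2=\sum|(T_i,q_i)|^2$. Let $Z$ be the set on which $|s|$, $|t|$, $|x_i-p_i|$ and $\delta$ are less than a small constant, and $|x_i-x_j|>\delta^{1/2}$ for $i\ne j$. This is a bounded semialgebraic manifold. The instantons $B_i$ may themselves be arbitrarily close to bubbling.

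Place $B_i$ on $X$ by the coordinate $y_i=g_s(x_i)^{1/2}(x-x_i)$. Choose a semialgebraic $C^{10}$ function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
$$\beta_i=\chi\Big(\frac{|y_i|}{\delta^{2/3}}\Big),\quad\gamma_i=\chi\Big(\frac{|y_i|}{\delta^{3/4}}\Big),\quad\gamma_0=1-\sum_{i\ge1}\gamma_i,\quad\beta_0=1-\sum_{i\ge1}\chi\Big(\frac{|y_i|}{\delta^{5/6}}\Big).$$
The approximate solution $A'$ is $B_i$ where $\beta_i=1$, is $\beta_ib_i+(1-\beta_i)a_t$ on the intervening annulus, and is $A_t$ elsewhere.

Let $P_i$ be $P_{B_i}$, applied to the Euclidean self-dual form with the given $g_s$-self-dual part. Define $Q$, $\pi$ and $R$ by
$$Q=\sum_{i\ge0}\beta_iP_i\gamma_i,\qquad \pi=\mathrm{pr}\,G_0\gamma_0,\qquad d_{A'}^+Q+\beta_0\pi=1+R.$$
Then
$$F^+(A'+Q\xi)=\beta_0(\kappa-\pi\xi)+\xi-\mathcal K\xi,\tag{3.1}$$
where $\mathcal K\xi=\beta_0\kappa-F^+(A')-R\xi-(Q\xi\wedge Q\xi)^+$. Everything is equivariant under $\Gamma$ and the groups $\mathrm O(k_i)$.

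Splicing the connections $\mathbb B_i$ in the same way gives a connection over $Z\times X$. A dot denotes the covariant derivative along a tangent vector $v$ to $Z$. Let $\alpha_i$ be the form given by (A1), with the motion of $x_i$ counted as a translation.

**Lemma 3.1.** *Uniformly on $Z$:*

(a) *$F^+(A')-\beta_0\kappa$ is $O(\delta^{2/3})$ in $\|\cdot\|_\sharp$ and $O(\delta^{4/3})$ in $\|\cdot\|_-$.*

(b) *$\|Q\xi\|_W\le C\|\xi\|_\sharp$ and $\|Q\xi\|_2+|\pi\xi|\le C\|\xi\|_-$. The norm of $R$ is $O(\delta^{1/12})$ for both $\|\cdot\|_\sharp$ and $\|\cdot\|_-$.*

(c) *$\dot A'=\beta_0\dot A_t+\sum\beta_i\alpha_i+O(\delta^{1/3}|v|)$ in $L^2$.*

(d) *$\|\dot Q\xi\|_2+|\dot\pi\xi|+\|\dot R\xi\|_-\le C\delta^{-1/3}|v|\,\|\xi\|_\sharp$.*

*Proof.* (a) The form is supported where some $|y_i|\le2\delta^{2/3}$. There it is bounded by $C(\delta^{2/3}|F_{B_i}|+\delta^{-2/3})$.

(b) The bounds on $Q$ and $\pi$ follow from Lemma 2.2, since the cutoffs have gradients bounded in $L^4$. There are three kinds of term in $R$.

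The first comes from the difference between $A'$ and the connection on the $i$th piece. After multiplication by $\beta_i$, this difference is $O(\delta^{1/3})$ in $W$.

The second comes from the metric. It is $\nabla_{B_i}P_i\gamma_i\xi$ times a coefficient that is $O(\delta^{2/3})$ in $L^\infty\cap L^4_1$. Use Lemma 2.2(c) for the strong norm and integration by parts for the weak one.

The third is $d\beta_i\wedge P_i\gamma_i\xi$. For $i=0$, the kernel bounds for $P_0$ show that $|P_0\gamma_0\xi|$ is at most $C\delta^{-3/4}\|\xi\|_2$, and at most $C\delta^{-3/2}\|\xi\|_-$, on the support of $d\beta_0$. For $i\ge1$, the form $u=G_{B_i}\gamma_i\xi$ is harmonic outside the support of $\gamma_i$. The maximum principle gives
$$|u|\le C(\delta^{3/4}/r)^2\min\big(\|\xi\|_\sharp,\ \delta^{-3/4}\|\xi\|_-\big),\qquad r\ge4\delta^{3/4},$$
and $r|\nabla u|$ obeys the same bound. Integrating over the support of $d\beta_i$ gives the claim in each case.

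(c) The motion of $y_i$ is an affine vector field $V$, equal to a translation plus $O(|v||y_i|)$. The second part contributes $O(|v|\,\||y|F_{B_i}\|_2)=O(\delta|v|)$. On the splicing annulus, (A4) gives $|\dot A'|\le C|v|/\delta$, and this annulus has volume $O(\delta^{8/3})$.

(d) The derivatives of the cutoffs are $O(|v|/\delta)$. So are the differences between the covariant derivative along $v$ and those on the pieces. Both are supported in the balls $|y_i|\le2\delta^{2/3}$, so their $L^4$ norms are $O(\delta^{-1/3}|v|)$, which suffices.

It remains to differentiate the $P_i$. The operator $P_0$ varies smoothly. For $i\ge1$, the variation of $B=B_i$ contributes
$$(1-P_Bd_B^+)(\alpha_i\cdot G_B\xi)-P_B[\alpha_i\wedge P_B\xi]^+,$$
as in Lemma 2.2(b). The motion of $y_i$ contributes $\mathcal L_VP_B\xi-P_B\mathcal L_V\xi$ and terms of order zero, where $\mathcal L_V$ is the covariant Lie derivative. By Lemma 2.2(a), all these are $O(|v|\|\xi\|_\sharp)$ in $L^2$ on the support of $\beta_i$. The bound on $\dot R$ follows by differentiating its definition. $\square$

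For fixed $z$, the operator $R$ is pseudodifferential of order zero with small symbol. By elliptic regularity, a small solution of $\xi-\mathcal K\xi=f$, or a solution of its linearisation, lies in $L^3$ when $f$ does. We use $\xi\in L^3$, connections in $L^3_1$ and gauge transformations in $L^3_2$ whenever we apply the implicit function theorem. No uniformity in these norms is needed.

**Proposition 3.2.** *The map $\mathcal K$ has a unique fixed point $\xi(z)$ with $\|\xi\|_\sharp\le\delta^{1/2}$, and $\|\xi(z)\|_-\le C\delta^{4/3}$. Put $A(z)=A'+Q\xi(z)$ and $\Psi(z)=\kappa-\pi\xi(z)$. Then*
$$F^+(A(z))=\beta_0\Psi(z),\qquad\|\dot A\|_2\le C|v|.$$
*If $g$ and $h$ are analytic, then for each $N$ there is an equivariant definable $C^1$ map $\Psi_N:Z\to H^2$ with*
$$|\Psi-\Psi_N|+|d\Psi-d\Psi_N|\le C_N\delta^N.$$

*Proof.* By Lemma 3.1 and (2.4), on the stated ball the derivative $\partial_\xi\mathcal K$ has norm $O(\delta^{1/12})$ for both norms. Also $\|\dot{\mathcal K}\xi\|_-\le C|v|$. This gives the fixed point, the bound on it, and $\|\dot\xi\|_-\le C|v|$. The bound on $\dot A$ follows.

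Let $\xi_j=\mathcal K^j(0)$. Measured in the weak norm, $\partial_\xi\mathcal K$ and $\dot{\mathcal K}\xi$ are Lipschitz functions of $\xi$ in the strong norm, with constants $C$ and $C\delta^{-1/3}|v|$. Induction gives
$$\|\xi-\xi_j\|_\sharp\le C_j\delta^{2/3+j/12},\qquad\|\dot\xi-\dot\xi_j\|_-\le C_j\delta^{j/12}|v|.$$
Take $\Psi_N=\kappa-\pi\xi_{12N}$.

For analytic data, elliptic regularity makes $A_t$ analytic jointly in $(s,t,x)$. The kernel of $G_0$ is jointly analytic off the diagonal. Near the diagonal it has Hadamard's form $U/r^2+V\log r^2+V'$, where $r$ is the distance and $U,V,V'$ are jointly analytic [Had]; see also [J, Chapter III]. Hadamard's majorant proof applies to systems with scalar principal symbol and is uniform in small complex parameters.

With (A3), this shows that $A'$ and the kernels of $Q$ and $\pi$ are constructible in all variables. The $x$-derivatives of a constructible function are constructible off a subanalytic set whose fibres over $Z$ are null. For fixed $z$ each $\xi_j$ lies in every $L^p$, $p<\infty$, so all the integrals converge absolutely. By (D3) and induction, $\xi_j$ and $\Psi_N$ are constructible. $\square$

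**3.2. Surjectivity.** In this section $s$ is not varied.

**Lemma 3.3.** *Let $\|\xi\|_\sharp\le\delta^{1/2}$ and $A=A'+Q\xi$. Every pair $(b,e)\in L^2\Omega^1\times H^2$ can be written as*
$$b=d_A\phi+\dot A'+\dot Q\xi+Q\eta,\qquad e=\dot\kappa-\dot\pi\xi-\pi\eta,$$
*with $\|\phi\|_W+|v|+\|\eta\|_-\le C(\|b\|_2+|e|)$.*

*Proof.* By iteration it suffices to solve with a relative error $o(1)$, meaning one that tends to zero as $Z$ is shrunk. By Lemma 3.1 we may then put $\xi=0$.

First subtract $(Q\eta,-\pi\eta)$ with $\eta=d_{A'}^+b-\beta_0e$. This reduces us to the case $\|d_{A'}^+b-\beta_0e\|_-=o(1)$.

Choose a partition of unity $\gamma_i'$ and cutoffs $\beta_i'$ equal to $1$ on the support of $\gamma_i'$. Take them all logarithmic within $2\delta^{5/6}\le|y_i|\le\delta^{2/3}$, so that their gradients are $o(1)$ in $L^4$. Then $d_{B_i}^+(\gamma_i'b)$ and $d_{A_0}^+(\gamma_0'b)-e$ are $o(1)$ in the weak norm. Hodge theory on the pieces gives $e=o(1)$ and
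$$\gamma_0'b=d_{A_0}\phi_0+\dot t+o(1),\qquad\gamma_i'b=d_{B_i}\phi_i+\alpha_i+o(1),$$
with $\dot t$ and $\alpha_i$ harmonic. By (A1) these forms determine $v$. Multiply by $\beta_i'$, add, and put $\phi=\sum\beta_i'\phi_i$. Lemma 3.1(c), (A4) and $\dot\kappa=o(|v|)$ finish the proof. $\square$

**Proposition 3.4.** *Let $A_n$ be ASD for $g_{s_n}$, with $s_n\to0$ and $A_n\to(A_0,\mathbf p)$. Along a subsequence there are parameters $z_n$, in one of the sets $Z$, such that*
$$[A_n]=[A(z_n)],\qquad\Psi(z_n)=0,\qquad\delta(z_n)\le\rho(A_n)^{4^{-l}}.$$
*Moreover $\delta$, $t$ and $x_i-p_i$ tend to zero, and $|x_i-x_j|\ge c\delta^{1/4}$ for $i\neq j$.*

*Proof.* We omit the index $n$.

**Step 1.** *Clusters.* Fix a neighbourhood $\mathcal U$ of $\mathbf p$ in which $A_0$ has energy less than $\varepsilon_0/4$. Let $\tau_j$ be the least radius for which one can remove $j$ balls from $\mathcal U$ and leave energy at most $\varepsilon_0$, and put $\tau_0=\infty$. By §2.3, $\tau_l\to0$ and $\tau_l\le C\rho(A)^{1/2}$.

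Let $m\le l$ be the largest index with $\tau_{m-1}\ge\tau_m^{1/4}$, and put $\tau=\tau_m$. Then $\tau\le\tau_l^{4^{1-l}}$. The centres $x_i'$ of the $m$ balls are at least $\tau^{1/4}-\tau$ apart, since otherwise two of the balls could be merged.

**Step 2.** *Inner pieces.* Put $r=\tau^{2/3}$ and fix a large $L$. By (2.1), on the annulus $r/L\le|x-x_i'|\le Lr$ there is a gauge in which $A$ is $O(\tau^{3/5})$ in scale-invariant $C^j$ norms. Cut off at its outer edge, and regard the result as a connection on $\mathbb R^4$ with the constant metric $g_s(x_i')$. Since $\|F_A\|_\sharp\le C$, its self-dual curvature is $O(\tau^{3/5})$ in $\|\cdot\|_\sharp$ and $O(\tau^{5/4})$ in $L^{4/3}$.

By Lemma 2.2 it equals $B_i+a_i$, where $B_i$ is an instanton and
$$\|a_i\|_W\le C\tau^{3/5},\qquad\|a_i\|_2\le C\tau^{5/4}.\tag{3.2}$$
Discard the indices for which $B_i$ is flat. By (A2) the other $B_i$ have data of size $O(\tau)$. Let $x_i$ be the centre determined by the trace, so that $|x_i-x_i'|\le C\tau$.

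**Step 3.** *Outer piece.* Cutting off at the inner edges gives a connection $A^\flat$ with small energy in $\mathcal U$ and $\|F^+\|_3\le C\tau^{3/5}r^{-2/3}\to0$. By Uhlenbeck's gauge fixing theorem, $A^\flat\to A_0$ in $L^3_1$ modulo gauge. In the Coulomb slice write $A^\flat=A_t+a_0$ with $a_0\perp H^1$. The elliptic estimate gives
$$\|a_0\|_{L^p_1}+|\kappa|\le C\|F^+(A^\flat)\|_p,\qquad p=4/3,\ 2,\ 3.$$
So $a_0$ satisfies (3.2), and $|\kappa|\le C\tau^{5/4}$.

We now have a parameter $z_0$ with $\delta\le C\tau$. Also $\delta\ge c\tau$. Otherwise balls of radius $o(\tau)$ about the $x_i$ would leave energy less than $\varepsilon_0$, contrary to the choice of $\tau$. These constants are independent of $L$, so we may assume that the splicing annuli for $z_0$ lie well inside the annuli of Step 2.

**Step 4.** *A short path.* On a splicing annulus, $A$ has the two potentials $b_i+a_i$ and $a_t+a_0$. After rescaling to unit size, both are $O(\tau^{3/5})$ in $L^{12}$. For $a_0$ this follows from Step 3, and for $a_i$ from interior estimates. So the transition function is $O(\tau^{3/5})$-close in $L^{12}_1$ to a constant. Absorb the constant into the framing of $B_i$ and cut off the rest.

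Thus $A$ differs from the spliced connection by a form $a$ with $\||a|^2\|_\sharp\le C\tau^{6/5}$ and $\|a\|_2\le C\tau^{5/4}$. Join them by a segment, and then deform the linear maps $g_s(x_i')^{1/2}$ to $g_s(x_i)^{1/2}$, which costs length $O(\tau^2)$. We obtain a path $(A_\sigma,e_\sigma)$ from $(A'(z_0),\kappa)$ to $(A,0)$. It has length $O(\tau^{5/4})$, and $\|F^+(A_\sigma)\|_\sharp+|e_\sigma|\le C\tau^{3/5}$ along it.

**Step 5.** *Lifting.* We lift this path, starting at $(1,z_0,0)$, through the map
$$(u,z,\xi)\longmapsto\big(u^*(A'+Q\xi),\ \kappa-\pi\xi\big).$$
By Lemma 3.3 this map is a submersion, and a lift can be continued locally while keeping $|z-z_0|$ at most a constant times the length travelled. That length is $o(\delta)$. By (3.1), $\|\xi\|_\sharp\le C\tau^{3/5}<\delta^{1/2}/2$ throughout.

The energy of the $B_i$ cannot concentrate, because their curvatures stay $L^2$-close to those of the compact family $A_\sigma$. By (A2), $z$ stays in a compact subset of $Z$. Passing to weak limits in $(u,\xi)$ and using elliptic regularity shows that the set of liftable $\sigma$ is closed. At the end of the path, (3.1) gives $\xi=\mathcal K\xi$ and $\Psi=0$. $\square$

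## 4. The first eigenvalue for generic metrics

The aim of this chapter is the following result.

**Proposition 4.1.** *For $g$ in a residual subset of $\mathcal R$, and for every $P$:*

(a) *$H^2_A=0$ whenever $\rho(A)>0$.*

(b) *Each $(A_0,\mathbf p)\in\overline M\setminus M$ with $\rho(A_0)=0$ has a neighbourhood in which $\mu(A)\ge\rho(A)^K$, for some $K$.*

**4.1. Variation of the metric.** For $A$ ASD and $\psi$ self-dual, define a symmetric tensor $S=S(A,\psi)$ by
$$\int_X\langle h,S\rangle=\Big(\frac d{ds}\Big|_{s=0}F_A^{+,\,g+sh},\ \psi\Big)_{L^2}.$$
Up to a constant, $S$ is the matrix $\langle F_a,\psi_b\rangle\in\Lambda^-\otimes\Lambda^+$ [F-U]. Two planes in $\mathfrak{su}(2)$ meet in a line, so the product of the second singular values of $F$ and $\psi$ is at most $C|S|$. Hence
$$|[F,F]|\,|[\psi,\psi]|\le C|S||F||\psi|.\tag{4.1}$$

If $\psi\in H^2_A$ is nonzero and $S=0$, then by analyticity one factor on the left vanishes identically, and §2.3 gives $\rho(A)=0$. Since $\mathcal E$ is dense among smooth tensors, the Sard–Smale theorem proves Proposition 4.1(a).

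**Lemma 4.2.** *For $g$ in a residual subset of $\mathcal R$ the following holds. For every $h\in\mathcal E$, every $P$ and every $N$ there is a $C$ such that*
$$\Big|\int_X\langle h,S(A,\psi)\rangle\Big|\le C\big(\|d_A^*\psi\|_2+\rho(A)^N\|\psi\|_2\big)\tag{4.2}$$
*for all $\psi$ and all ASD connections $A$ with $\|F_A\|_\infty\ge C$.*

*Proof.* Fix a line $g_s=g+sh$ and one of its charts $Z$. Apply Lemma 2.1 to the graph of $\Psi_j/\delta^j$ over the set $\{|\Psi_j|\le C_j\delta^j\}$, which contains the zeros of $\Psi$. For all but finitely many $s$ we obtain, at each zero of $\Psi$ above $s$, a vector $v$ with
$$\dot s=1,\qquad|v|\le C_s,\qquad|d\Psi(v)|\le C_s\delta^{j-1}.$$
Differentiate $F^+(A(z))=\beta_0\Psi$ along $v$ and pair with $\psi$. Since $\|\dot A\|_2\le C|v|$, this gives (4.2) with $\delta^{j-1}$ in place of $\rho^N$.

By Proposition 3.4, countably many charts cover a neighbourhood of all ideal boundary points over the line, using only parameters with $\delta\le\rho^{4^{-l}}$. For each $s$, finitely many suffice. Hence (4.2) holds for $(g_s,h)$, all $P$ and all $N$, unless $s$ lies in a countable set.

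The set of pairs $(g,h)$ for which this fails is a Suslin set, so it has the Baire property. We apply the Kuratowski–Ulam theorem [Ke]. For fixed $h\neq0$, the exceptional $g$ meet each line parallel to $h$ in a countable set, so they form a meagre set. Therefore the exceptional pairs are meagre. It follows that for residual $g$ the admissible $h$ are residual in $\mathcal E$. They form a linear subspace, which must then be all of $\mathcal E$. $\square$

**4.2. Proof of Proposition 4.1(b).** Let $g$ be as in Lemma 4.2. Suppose that $A_n\to(A_0,\mathbf p)$, with $0<\rho_n=\rho(A_n)\to0$ and $\mu(A_n)\le\rho_n^n$. We pass to subsequences freely. Call a sequence *negligible* if it is $O(\rho_n^N)$ for every $N$.

Let $\psi_n$ be a unit lowest eigenform. As in Lemma 2.2, $\|\psi_n\|_\infty\le C$, so $\psi_n$ converges on $X\setminus\mathbf p$ to a nonzero limit. In local Coulomb gauges on $X\setminus\mathbf p$, the sequences $A_n$ and $\psi_n$ are *uniformly analytic*: they extend boundedly to fixed complex neighbourhoods. We use two classical facts about such sequences.

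**(N1)** Negligibility on an open set implies negligibility, with all derivatives, on compact subsets of a connected domain. This is the two-constants theorem.

**(N2)** If a product is negligible, then one factor is negligible along a subsequence. Indeed, by Cartan's lemma a factor with supremum at least $\rho_n^C$ on a ball is at least $\rho_n^{C'}$ on more than half of it.

**Step 1.** *The tensors $S_n=S(A_n,\psi_n)$ are locally negligible on $X\setminus\mathbf p$.* By (4.2) and the Banach–Steinhaus theorem, the norms $e_n$ of $S_n$ in $\mathcal E^*$ are negligible.

Fix $y_0\notin\mathbf p$. Extend $S_n$ analytically to an ambient neighbourhood of $y_0$, and let $S_{n,j}$ be its Taylor polynomial of degree $j$. Then $|S_n-S_{n,j}|\le(C|y-y_0|)^j$ near $y_0$, and $|S_{n,j}|\le C^j$ on $X$. Also $\|S_n\|_1\le C$.

Test $S_n$ against $e^{-Lj|y-y_0|^2}S_{n,j}$, whose norm in $\mathcal E$ is at most $e^{CLj}$. For large $L$ this gives
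$$e^{-j}\int_{|y-y_0|\le L^{-1/2}}|S_n|^2\le e_ne^{CLj}+(C/\sqrt L)^j.$$
Fix $L$ large, and take $j$ to be the integer part of a small multiple of $|\log e_n|$. The claim follows from (N1).

**Step 2.** *Weights.* By §2.2, $|[F,F]|^2$ is a nonzero rational function of bounded degree for each non-flat instanton of charge at most $l$. So there is a $D$ such that none of them has $|[F,F]|=O(r^{-D})$.

With $y_n^i$ as in (2.2), and using ambient distances, put
$$w_n(x)=\prod_{I\ne\emptyset}\Big(\sum_{i\in I}|x-y_n^i|^2\Big)^{c_{|I|}/2},\qquad\theta_j=\sum_{i=1}^j\binom jic_i.$$
Choose $c_1,c_2,\dots>0$ successively so that $\theta_j\notin\mathbb Z$, $\theta_1>D$ and $\theta_j>2j(\theta_{j-1}+1)$. Note that $w_n\ge c\,d_n^{C}$ and $|\nabla^k\log w_n|\le C_kd_n^{-k}$.

Suppose that $d_n(x_n)\to0$, and rescale about $x_n$ by $d_n(x_n)$. Some number $j\ge1$ of the centres converge to points of $\mathbb R^4$, forming a set $\Sigma$, and $w_n/w_n(x_n)$ converges to a weight $w$. It is comparable to $r^{\theta_i}$ at a point of multiplicity $i$, and to $r^{\theta_j}$ at infinity. Let $d$ be the distance to $\Sigma$. We need two facts.

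**(L1)** *A harmonic function $f$ on $\mathbb R^4\setminus\Sigma$ with $|f|\le Cw^{-1}d^{-2}$ vanishes.* If $\Sigma$ is one point, this holds because $\theta_j\notin\mathbb Z$. Otherwise $f$ is the sum of its principal parts. Then $f\prod_{p\in\Sigma}|x-p|^{2\lfloor\theta_{j-1}\rfloor+2}$ is a polynomial tending to zero at infinity.

**(L2)** *A solution of $d_B^*(w^2d_B\sigma)=0$ which is $O(w^{-1})$ near $\Sigma$ obeys the maximum principle across $\Sigma$.* Indeed $|\sigma|$ is a subsolution of the scalar equation. Near a point of multiplicity $i$ we have $r\partial_r\log w=\theta_i+o(1)$, so $r^{-\theta_i-1}$ is a supersolution which dominates $|\sigma|$. The same argument applies on $X$ at a point of $\mathbf p$, with $w=\lim w_n$.

**Step 3.** *Growth of the curvature.* Let $W_n$ be the maximum of $w_nd_n^2|F_{A_n}|$, attained at $x_n$. Suppose $d_n(x_n)\to0$, and rescale. If $d_n^2|F_{A_n}|(x_n)$ stays away from zero, the limit is a non-flat instanton with $|F|=O(r^{-D})$, which is impossible. Otherwise the limit connection is flat, and the normalised curvature converges to a nonzero harmonic form, contrary to (L1).

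So $x_n$ stays away from $\mathbf p$. The uniformly analytic forms $F_{A_n}/W_n$ therefore have a nonzero limit on $X\setminus\mathbf p$. Splitting the integral for $\rho_n$ at $d_n=\rho_n$ gives $\rho_n\le CW_n\rho_n^{-C}+C\rho_n^2$. Thus $W_n\ge\rho_n^{C'}$.

**Step 4.** *An almost parallel section.* Fix $p\in\mathbf p$ and a small closed ball $\mathcal D$ about it. Choose a ball $U\subset\mathcal D\setminus\{p\}$ on which the limits of $\psi_n$ and of $F_{A_n}/W_n$ each have a nowhere vanishing component. By Step 1, (4.1) and (N2), one of these two sequences, say $\phi_n$, has $[\phi_n,\phi_n]$ negligible on $U$. Also $d_{A_n}\phi_n$ is negligible.

Normalise the nonvanishing component to a unit section $\sigma_n^0$. Up to negligible errors we have $\phi_n=\sigma_n^0\otimes\omega_n$, and hence $\nabla\sigma_n^0\wedge\omega_n=0$. Since $\omega_n$ is uniformly nondegenerate, $\nabla\sigma_n^0$ is negligible.

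Radial parallel transport extends such a section to a larger ball, and its covariant derivative remains negligible by (N1). Two such sections which agree at a point differ negligibly. Since $\mathcal D\setminus\{p\}$ is simply connected, continuation along chains of balls and a partition of unity extend $\sigma_n^0$ to all of it. The derivatives of $\sigma_n^0$, and $|\sigma_n^0|-1$, are negligible on compact subsets.

**Step 5.** *Propagation towards the bubbles.* Solve
$$d_{A_n}^*(w_n^2d_{A_n}\sigma_n)=0\ \text{ in }\mathcal D\setminus\{y_n^i\},\qquad\sigma_n=\sigma_n^0\ \text{ on }\partial\mathcal D,$$
with $|\sigma_n|\le2$, by exhaustion and the maximum principle. The form $b_n=\nabla\sigma_n$ satisfies the elliptic system $d_{A_n}^+b_n=0$, $d_{A_n}^*(w_n^2b_n)=0$. Since $|b_n|\le C/d_n$, the function $w_nd_n|b_n|$ attains its maximum $W_n'$ at some $x_n$.

We claim that $W_n'$ is negligible. Suppose instead that $W_n'\ge\rho_n^C$ along a subsequence.

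If $x_n$ stays away from $p$, then $(\sigma_n-\sigma_n^0)/W_n'$ converges in $C^1_{\rm loc}(\mathcal D\setminus\{p\})$ to a nonzero solution. It is $O(w^{-1})$ and vanishes on $\partial\mathcal D$, contrary to (L2).

Otherwise rescale, and divide $\sigma_n$ by $d_n|b_n|(x_n)$. We obtain an instanton $B$ and a nonzero limit $b$ with $|b|\le w^{-1}d^{-1}$.

If $B$ is flat, then $db$ is harmonic and vanishes by (L1). So $b=d\sigma$ with $\sigma\to0$ at infinity, contrary to (L2).

If $B$ is not flat, the identity $[F,\sigma_n]=d_{A_n}b_n$ bounds the normalised sections at a point where $[F_B,F_B]\ne0$. So they converge to a section $\sigma$ with $\nabla_B\sigma=b$, and $|\sigma|$ has a limit at infinity. By (L2) this limit is nonzero. Then $[F_B,\sigma]=O(r^{-D})$ forces $[F_B,F_B]=O(r^{-D})$, which is impossible. This proves the claim.

It follows that $\nabla\sigma_n$ and $[F_{A_n},\sigma_n]$ are negligible on $\{d_n\ge c\rho_n\}$, away from $\partial\mathcal D$. Integrating from $\partial\mathcal D$ shows that $|\sigma_n|\to1$ on $\{d_n\ge\rho_n\}$. So $[F_{A_n},F_{A_n}]$ is negligible on this set near each point of $\mathbf p$, and by (N1) on the rest of $X$. Finally (2.2) gives $\rho_n\le C\rho_n^2$, a contradiction. $\square$

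## 5. Finite volume and diameter

**5.1. Projection from a definable zero set.** Let $g$ be as in Proposition 4.1, put $s=0$, and fix a boundary point with $\rho(A_0)=0$ and $H^2\neq0$. By Propositions 3.4 and 4.1 there is a $K$ such that $\mu(A(z))\ge\delta^K$ for the parameters supplied by Proposition 3.4. Put $N=4K+10$, and let $\nu(z)$ be the least singular value of the adjoint of $d\Psi_N$. For a small $\delta_0$, define
$$Y=\{z\in Z:\ \delta<\delta_0,\ \Psi_N(z)=0,\ \nu(z)\ge\delta^{K+1}\}.$$
This set is bounded, definable and invariant, and has codimension at least $\dim H^2$.

**Proposition 5.1.** *The map $\Phi(z)=[\Pi A(z)]$ is defined near $Y$, takes values in $M^\circ$, and has bounded differential on $Y$. The finitely many sets $\Phi(Y)$ cover the intersection of $M$ with a neighbourhood of $(A_0,\mathbf p)$.*

*Proof.* Write $A=A(z)$ and assume that $|\Psi(z)|\le C\delta^N$. Differentiating (3.1) gives
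$$d_A^+Q+\beta_0\pi=1-\partial_\xi\mathcal K,\qquad d_A^+\dot A=\beta_0\,d\Psi_N(v)+O(\delta^{N-1}|v|),\tag{5.1}$$
with the error measured in $L^2$.

Let $z\in Y$, and let $\psi$ be a unit self-dual form. The first identity gives $\psi=d_A^+Q\eta+\beta_0e$ with $\|Q\eta\|_2+|e|\le C$. Write $e=d\Psi_N(v)$ with $|v|\le C\delta^{-K-1}$, and pair with $\psi$. We obtain $\mu(A)\ge c\delta^{K+1}$.

So Lemma 2.2(b) applies, and together with Proposition 3.2 it bounds $d\Phi$. The connection $\Pi A$ has $H^2=0$. It is irreducible, because its energy is concentrated, while reducible ASD connections have uniformly bounded curvature.

Next suppose only that $|\Psi|\le C\delta^N$ and $\mu=\mu(A)\ge\delta^{K+1}$. We claim that $(d\Phi,d\Psi_N)$ has a right inverse of norm at most $C/\mu$. Given a harmonic form $\alpha\in H^1_{\Pi A}$ and $e\in H^2$, put $b=\alpha+P_A(\beta_0e)$. Lemma 3.3, with $\dot\xi$ absorbed into $\eta$, gives
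$$b=d_A\phi+\dot A+Q\eta,\qquad e=d\Psi(v)-\pi\eta,$$
where $\|\phi\|_W+|v|\le C\mu^{-1}(\|\alpha\|_2+|e|)$. Compute $d_A^+b-\beta_0e=d_A^+\alpha$ by means of (5.1). The result is
$$\|\eta\|_-\le C\mu^{-3}\delta^{N-1}(\|\alpha\|_2+|e|).$$
By Lemma 2.2(b) and gauge equivariance, $(d\Phi(v),d\Psi_N(v))$ equals $(\alpha,e)$ with relative error $O(\mu^{-4}\delta^{N-1})=o(1)$. This proves the claim.

Finally let $z_0$ be supplied by Proposition 3.4, so that $\Phi(z_0)=[A(z_0)]$ and $|\Psi_N(z_0)|\le C\delta^N$. Follow for unit time the curve of least speed satisfying
$$d\Phi(\dot z)=0,\qquad d\Psi_N(\dot z)=-\Psi_N(z_0).$$
Since $\Phi$ is constant along it, Lemma 2.2(b) keeps $\mu(A(z))\ge\mu(A(z_0))/2$. The curve therefore has length $O(\delta^{N-K})$. The same lemma keeps $A(z)$ close in $W$ to one gauge orbit, so by (A2) the curve stays in a compact subset of $Z$. It ends at a point with $\Psi_N=0$ and $\nu\ge c\delta^K$, hence in $Y$.

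Thus every sequence in $M$ converging to $(A_0,\mathbf p)$ has a subsequence in one of the sets $\Phi(Y)$. $\square$

**5.2. Proof of Theorem 1.1.** Near every point of $\overline M$, the space $M$ is covered by finitely many images $\Phi(Y)$, where $Y$ is bounded and definable and $\Phi$ has bounded differential. There are three cases.

At a point of $M$, use the Kuranishi model $Y=\kappa^{-1}(0)$. The map $\kappa$ is real-analytic in $t$ for every smooth metric, because the ASD equation is polynomial in the connection. The subsets corresponding to $M^*$ and $M^\circ$ are defined by the stabiliser of $t$ and the rank of $d\kappa$, so they are definable too.

At a boundary point with $H^2_{A_0}=0$, take $Y=Z$ and $\Phi=[A(z)]$, by Propositions 3.2 and 3.4. These points lie in $M^\circ$, as in §5.1. No analyticity is needed here.

The remaining boundary points occur only in case (1). They have $\rho(A_0)=0$ by Proposition 4.1(a), and Proposition 5.1 applies.

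By compactness of $\overline M$, finitely many such sets suffice. By (D2), each of $M$, $M^*$, $M^\circ$ is a finite union of path-connected sets which are totally bounded for their own path distance. This proves the assertions about components, diameter and completion.

For the volume, let $d=\dim M^\circ$ and let $Y$ be a set with image in $M^\circ$. The orbits of $\Gamma$ and the $\mathrm O(k_i)$ in $Y$ have dimension $\dim\Gamma+\sum\dim\mathrm O(k_i)$, since the stabilisers are finite. A definable set of orbit representatives therefore has dimension at most
$$8l+\dim H^1-\dim H^2-\dim\Gamma=d.$$
By (D1) it has finite $d$-dimensional volume, and hence so does $\Phi(Y)$. The last sentence of the theorem is Proposition 4.1(a). $\square$

## 6. An end of infinite length

In this chapter $G=\mathrm{SU}(2)$, $c_2=1$ and $b^+=1$. The ends lie over the zeros of the harmonic self-dual form [T84], [D87]. We shall need the next term in the obstruction.

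**6.1. A degenerate metric.** Write the symplectic form of $\mathbb{CP}^2$ in a Darboux chart as $\operatorname{Re}(dw_1\wedge dw_2)$, and blow up the origin using the complex coordinates $w$. On $X=\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ we obtain a closed form $\omega$. Near a point $p$ of the exceptional curve,
$$\omega=\operatorname{Re}\Omega,\qquad\Omega=z_1\,dz_1\wedge dz_2.$$
Choose a metric $g_*$ which is Hermitian near that curve, is Euclidean near $p$, and makes $\omega$ self-dual everywhere.

Near $p$, let $\omega_1$ be the Kähler form, put $\omega_2+i\omega_3=dz_1\wedge dz_2$, and let $y$ be the radial vector field. Since $\omega(p)=0$ and $b^+=1$, there are one-forms $a_j$ on $X\setminus\{p\}$ with $d^+a_j=0$ and with $a_j-r^{-4}\iota_y\omega_j$ smooth at $p$. Put
$$\Lambda=\int_X\omega\wedge a_2\wedge a_3.$$
The singular part of $a=a_2+ia_3$ is $\vartheta=r^{-4}(z_1dz_2-z_2dz_1)$. We have $\omega\wedge\vartheta\wedge\bar\vartheta=0$ by type, so the integral converges absolutely.

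**Lemma 6.1.** *The metric $g_*$ can be chosen so that $\Lambda\ne0$.*

*Proof.* Near $p$ we have $\omega\wedge\vartheta=d\varphi_0$, where $\varphi_0=\frac12z_2r^{-2}d\bar z_1\wedge d\bar z_2$. Since $b_3(X)=0$, it follows that $\omega\wedge a=d\varphi$, with $\varphi$ self-dual and $\varphi-\varphi_0$ smooth at $p$.

Vary the conformal structure by $m=\phi\otimes\operatorname{Im}\Omega\in\operatorname{Hom}(\Lambda^-,\omega^\perp)$, where $\phi$ is a real anti-self-dual form supported in a small ball near $p$ but not containing it. This can be done keeping $\omega$ self-dual. Then $d^+\dot a=\pm m(da)$, and integration by parts gives
$$\dot\Lambda=\pm\operatorname{Im}\int\langle\varphi,\operatorname{Im}\Omega\rangle\langle\phi,d\bar a\rangle.$$
The leading part of the coefficient of $\phi$ is a nonzero multiple of $r^{-2}\operatorname{Re}(z_1z_2\,d\bar\vartheta)$. The real and imaginary parts of $d\vartheta$ are pointwise independent, so this is nonzero when $z_1z_2\ne0$. Hence $\Lambda$ is not constant. $\square$

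**6.2. The second-order term.**

**Lemma 6.2.** *Let $g_n\to g_*$ and $\omega^n\to\omega$ smoothly, with $\omega^n$ closed and $g_n$-self-dual. Let $A_n$ be $g_n$-ASD connections converging to the trivial connection with a bubble at $p$. They have centres $x_n\to p$ and scales $\lambda_n\to0$ such that, with $r=\operatorname{dist}(x_n,\cdot)$,*
$$|F_{A_n}|\le\frac{C\lambda_n^2}{(\lambda_n+r)^4},\qquad|\omega^n(x_n)|\le C\lambda_n^2,\qquad\frac{\langle\omega^n(x_n),\omega_1\rangle}{\lambda_n^2}\to c_0\Lambda,$$
*where $c_0\ne0$ is a universal constant.*

*Proof.* We omit $n$. Start with any centre and scale for the bubble, and put $\varepsilon=\sup(\lambda+r)^4|F|$. Then $c\lambda^2\le\varepsilon\to0$.

Cut $A$ off at a fixed radius and transfer it to $\mathbb R^4$ by normal coordinates. Its Euclidean self-dual curvature is $O(r^2|F|)$ inside and $O(\varepsilon)$ on the cutoff annulus. It is therefore $O(\varepsilon|\log\varepsilon|)$ in $\|\cdot\|_\sharp$ and $O(\varepsilon)$ in $L^{3/2}$.

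Lemma 2.2 gives $A=I+\alpha$ on a fixed ball, where $I$ is a one-instanton and $\alpha=-d_A^*G_A\zeta$, with $\|\zeta\|_{3/2}\le C\varepsilon$. Kato's inequality gives $\|G_A\zeta\|_6\le C\varepsilon$. Caccioppoli's inequality then gives
$$\|\alpha\|_{L^2(B_r)}\le C\varepsilon r^{1/3}.\tag{6.1}$$
From now on let $x$ and $\lambda$ be the centre and scale of $I$. In singular gauge,
$$I=\frac{\lambda^2}{r^2(r^2+\lambda^2)}\sum_je_j\,\iota_y\omega_j,$$
for a standard basis $e_j$ of $\mathfrak{su}(2)$. As $X$ is simply connected, the potential $I+\alpha$ extends to a potential $\mathsf a$ on $X\setminus\{x\}$. It is $O(\varepsilon)$, with derivatives, away from $p$.

We claim that $\varepsilon\le C\lambda^2$. Otherwise the supremum is attained at a radius $r\gg\lambda$. If $r\to0$, rescale to unit size. The curvature then has size $m=\varepsilon/r^2\le C$, while $\|\mathsf a\|_2=o(m)$ on a unit annulus by (6.1). Pairing $F=d_A\mathsf a-\mathsf a\wedge\mathsf a$ with a cutoff times $F$ gives $m^2=o(m^2)$, which is absurd. If $r$ stays away from zero, then $\mathsf a/\varepsilon$ converges off $p$ to an $L^2$ form which is killed by $d^+$ and is not closed. The equation extends across $p$, so this is impossible too.

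Thus $\mathsf a/\lambda^2$ converges off $p$. By (6.1) and the argument just given, its limit is $\sum e_j(a_j+d\phi_j)$, with $\|d\phi_j\|_{L^2(B_r)}\le Cr^{1/3}$. Integration by parts shows that the terms $d\phi_j$ do not change $\Lambda$.

Let $\chi_\lambda$ be a radial cutoff vanishing for $r\le2\lambda$ and equal to $1$ for $r\ge4\lambda$. Then
$$\int\chi_\lambda\,\omega^n\wedge F=\int\omega^n\wedge(-d\chi_\lambda\wedge\mathsf a+\chi_\lambda\,\mathsf a\wedge\mathsf a),\tag{6.2}$$
and the left side is zero. Fix a small $r_1$, and consider first the ball $B_{r_1}$.

The Euclidean self-dual parts of $d\chi_\lambda\wedge I$ and $I\wedge I$ are radial multiples of $\sum e_j\omega_j$. Since $\omega^n$ is harmonic and self-dual, for $r\ge\lambda$ the spherical means of its Euclidean self-dual part differ from their central value by $O(r^2|\omega^n(x)|+r^3)$. Its anti-self-dual part obeys the same bound. For a constant self-dual form, the identity $(I\wedge I)^+=-d^+I$ reduces the integral to a boundary term. So the terms involving only $I$ contribute
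$$c\lambda^2\sum_j\langle\omega^n(x),\omega_j\rangle e_j+o(\lambda^2)|\omega^n(x)|+O(\lambda^4r_1),\qquad c\ne0.$$
By (6.1), summed over dyadic annuli, the terms involving $\alpha$ contribute $o(\lambda^2)|\omega^n(x)|+O(\lambda^4r_1^{1/3})$.

The integral outside $B_{r_1}$ is $O(\lambda^4)$, so $\omega^n(x)=O(\lambda^2)$. Now divide by $\lambda^4$, take the $e_1$ component, and let first $n\to\infty$ and then $r_1\to0$. $\square$

**6.3. Proof of Theorem 1.2.** Write $z_1=u_1+iv_1$ and $z_2=u_2+iv_2=\varrho e^{i\theta}$. Let
$$f=\pm\epsilon\,\chi_*(\varrho)\,e^{-1/\varrho}\sin(\theta-1/\varrho),$$
where the sign is that of $c_0\Lambda$, and $\chi_*\ge0$ is a smooth cutoff supported in $\varrho<\varrho_*$ and equal to $1$ near $0$. Since $\int f\,du_2dv_2=0$, the form $f\,du_2\wedge dv_2$ has a primitive supported in this disc. Add $\frac12f(u_1dv_1-v_1du_1)$ to it, cut off in $|z_1|$, and add the differential of the result to $\omega$. We obtain a closed form $\omega_f$ which near $p$ equals
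$$f\omega_1+u_1\big(\omega_2+\tfrac12df\wedge dv_1\big)-v_1\big(\omega_3+\tfrac12df\wedge du_1\big).$$

For small $\epsilon$, the three forms displayed span the self-dual forms of a smooth conformal structure. Since $\omega\ne0$ where we cut off in $|z_1|$, this extends to a metric $g_f$ making $\omega_f$ self-dual, with $g_f\to g_*$ as $\epsilon\to0$. The Euclidean product $\langle\omega_f,\omega_1\rangle$ is $2f$.

**Step 1.** *Confinement.* Let $\mathcal V\subset M$ be the set where $\int\operatorname{dist}(p,\cdot)^2|F|^2<\epsilon_1$. By Lemma 6.2, if $\epsilon_1$ is small and $g_f$ is close to $g_*$, each point of $\mathcal V$ has a centre and scale with
$$c\lambda^2\le\pm f(x),\qquad|z_1(x)|\le C\lambda^2.\tag{6.3}$$
Choose $\varrho_*$ small, and then $\epsilon$ small. The curvature bound of Lemma 6.2 shows that the defining integral is less than $\epsilon_1/2$ on $\mathcal V$. So $\mathcal V$ is open and closed in $M$.

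**Step 2.** *Regularity.* The forms $da_j$ are pointwise independent on some small ball $U$ near $p$ on which $\omega\ne0$. By the proof of Lemma 6.2, we may assume that every connection in $\mathcal V$ has curvature of rank three on $U$. In particular it is irreducible.

Perturb the conformal structure in $U$, keeping $\omega_f$ self-dual. An element of $H^2_A$ orthogonal to all these variations has the form $\sigma\otimes\omega_f$ on $U$. Then $\nabla_A\sigma=0$, so $\sigma=0$, and the element vanishes by unique continuation. By the Sard–Smale theorem, an arbitrarily small such perturbation makes $\mathcal V\subset M^\circ$. Step 1 is unaffected, since $\omega_f$ is unchanged.

**Step 3.** *One component reaches $p$.* Use the chart of Proposition 3.2 with $l=1$, $A_0$ trivial and $q=\lambda>0$. Apply (6.2) to $A(z)$. Since $\|Q\xi\|_2\le C\lambda^{4/3}$, we find, in the frame used for gluing,
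$$\Psi(x,\lambda)=c\lambda^2\omega_f(x)+o(\lambda^2),\qquad c\ne0.$$

The form $\omega_f$ vanishes transversally along the spiral $z_1=0$, $\theta=1/\varrho$, for small $\varrho>0$. Choose a continuous family of shrinking normal three-discs along this spiral, and a continuous small function $\lambda$ on it, so that $\Psi$ has degree $\pm1$ on each disc.

Sort the zeros of $\Psi$ by the component of $\mathcal V$ containing their image. The degree contributed by each component is locally constant along the spiral, and some contribution is nonzero. So one component $\mathcal C$ contains connections converging to the ideal point $p$.

**Step 4.** *Length.* Extend $z_2$ to a smooth function on $X$, and let $\zeta(A)$ be its average against the energy density. As in [D89], integration by parts gives $|\dot\zeta|\le C\|\dot A\|_2$.

On $\mathcal V$, Lemma 6.2 and (6.3) give $|\zeta-z_2(x)|\le C\lambda\le Ce^{-1/(2\varrho)}$ and $\sin(\theta-1/\varrho)>0$. For small $\varrho_*$ it follows that $\zeta\ne0$ and
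$$\arg\zeta-1/|\zeta|\in(-1,\pi+1)\pmod{2\pi}.$$
Consider a path in $\mathcal C$ along which $1/|\zeta|$ crosses the interval $[10j,10(j+1)]$. Then $\arg\zeta$ changes by at least $4$, so the path has length at least $c/(j+1)$. By Step 3, $|\zeta|$ takes arbitrarily small values on $\mathcal C$. The harmonic series diverges, so $\mathcal C$ has infinite diameter. $\square$

## References

[C-M] R. Cluckers and D. J. Miller, *Stability under integration of sums of products of real globally subanalytic functions and their logarithms*, Duke Math. J. **156** (2011) 311–348.

[C-G-T] E. Corrigan, P. Goddard and S. Templeton, *Instanton Green functions and tensor products*, Nuclear Phys. B **151** (1979) 93–117.

[D-M-M] H. Doi, Y. Matsumoto and T. Matumoto, *An explicit formula of the metric on the moduli space of BPST-instantons over $S^4$*, A Fête of Topology, Academic Press, 1988, 543–556.

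[D86] S. K. Donaldson, *Connections, cohomology and the intersection forms of four manifolds*, J. Differential Geom. **24** (1986) 275–341.

[D87] S. K. Donaldson, *Irrationality and the h-cobordism conjecture*, J. Differential Geom. **26** (1987) 141–168.

[D89] S. K. Donaldson, *Compactification and completion of Yang–Mills moduli spaces*, Lecture Notes in Math. **1410**, Springer, 1989, 145–160.

[D90] S. K. Donaldson, *Instantons in Yang–Mills theory*, Proc. IMA Conference on Geometry and Particle Physics, Oxford University Press, 1990, 59–75.

[D-K] S. K. Donaldson and P. B. Kronheimer, *The Geometry of Four-Manifolds*, Oxford University Press, 1990.

[vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.

[vdD-M] L. van den Dries and C. Miller, *On the real exponential field with restricted analytic functions*, Israel J. Math. **85** (1994) 19–56.

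[F95] P. M. N. Feehan, *Geometry of the ends of the moduli space of anti-self-dual connections*, J. Differential Geom. **42** (1995) 465–553; arXiv:1504.05741.

[F-L] P. M. N. Feehan and T. G. Leness, *Donaldson invariants and wall-crossing formulas. I: Continuity of gluing maps*, arXiv:math/9812060.

[F-U] D. S. Freed and K. K. Uhlenbeck, *Instantons and Four-Manifolds*, second edition, Springer, 1991.

[G90] D. Groisser, *The geometry of the moduli space of $\mathbb{CP}^2$ instantons*, Invent. Math. **99** (1990) 393–409.

[G-P87] D. Groisser and T. H. Parker, *The Riemannian geometry of the Yang–Mills moduli space*, Comm. Math. Phys. **112** (1987) 663–689.

[G-P89] D. Groisser and T. H. Parker, *The geometry of the Yang–Mills moduli space for definite manifolds*, J. Differential Geom. **29** (1989) 499–544.

[G-P97] D. Groisser and T. H. Parker, *Sharp decay estimates for Yang–Mills fields*, Comm. Anal. Geom. **5** (1997) 439–474.

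[Hab] L. Habermann, *On the geometry of the space of Sp(1)-instantons with Pontrjagin index 1 on the 4-sphere*, Ann. Global Anal. Geom. **6** (1988) 3–29.

[Had] J. Hadamard, *Lectures on Cauchy's Problem in Linear Partial Differential Equations*, Yale University Press, 1923.

[J] F. John, *Plane Waves and Spherical Means Applied to Partial Differential Equations*, Interscience, 1955.

[Ke] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[K-O-S] K. Kurdyka, P. Orro and S. Simon, *Semialgebraic Sard theorem for generalized critical values*, J. Differential Geom. **56** (2000) 67–92.

[K-P] K. Kurdyka and A. Parusiński, *Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture*, Adv. Stud. Pure Math. **43** (2006) 137–177.

[Ma] A. Maciocia, *Metrics on the moduli spaces of instantons over Euclidean 4-space*, Comm. Math. Phys. **135** (1991) 467–482.

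[Pe] X.-W. Peng, *Asymptotic behavior of the $L^2$ metric on moduli spaces of Yang–Mills connections*, Math. Z. **220** (1995) 127–158.

[T82] C. H. Taubes, *Self-dual Yang–Mills connections on non-self-dual 4-manifolds*, J. Differential Geom. **17** (1982) 139–170.

[T84] C. H. Taubes, *Self-dual connections on 4-manifolds with indefinite intersection matrix*, J. Differential Geom. **19** (1984) 517–560.

[T88] C. H. Taubes, *A framework for Morse theory for the Yang–Mills functional*, Invent. Math. **94** (1988) 327–402.
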